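\documentclass[12pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[proposition]{Example}

\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\bfm}{\mathbf m}
\newcommand{\bfn}{\mathbf n}
\newcommand{\dist}{\operatorname{dist}}
\numberwithin{equation}{section}

\begin{document}

\title{A predual of $\ell_1$ which is not a uniform retract of its bidual}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Lindenstrauss asked in 1964 whether every Banach space is a Lipschitz retract of its bidual. Kalton found a non-separable counterexample and left the separable case open. We give a negative answer among the preduals of $\ell_1$. For each $\lambda>2$, by prescribing weak$^*$-limits of the point masses, we construct a space $E$ with $d(E^*,\ell_1)\leq\lambda$ whose unit ball is not even a uniform retract of the unit ball of $E^{**}$. The constant $2$ cannot be lowered: if $d(X^*,\ell_1)<2$, then the unit ball of $X$ is an absolute uniform retract. We also show that every separable isometric $L_1$-predual is an absolute Lipschitz retract. Variants of the construction give a counterexample all of whose iterated duals are separable, and a space with the finite-infinite intersection property which is not complemented in its bidual.
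\end{abstract}

\section{Introduction}

A Banach space which is not complemented in its bidual may still be a nonlinear retract of it. For example, there is no bounded projection of $\ell_\infty$ onto $c_0$, but Lindenstrauss showed in \cite{lin} that there is a Lipschitz retraction. He proved that $c_0$, and $C(K)$ for compact metric $K$, are Lipschitz retracts of every metric space containing them; the best constant for $C(K)$ was later found in \cite{kext}. In the same paper he asked whether every Banach space is a Lipschitz retract of its bidual. Kalton \cite{klip} constructed a non-separable space for which even a uniformly continuous retraction between the unit balls fails to exist, and gave a positive answer for spaces with an unconditional finite-dimensional decomposition. His counterexample rests on the quotient map $\ell_\infty\to\ell_\infty/c_0$. The separable case is discussed in the survey \cite{glz}, and is recorded as open as recently as \cite{sofi}. We know of no earlier solution.

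In this paper we answer the separable problem negatively, with a space whose dual is isomorphic to $\ell_1$. Such spaces are a natural test case. They have a basis, a separable dual and the local structure of $c_0$. Moreover their biduals are injective, so for them the problem asks exactly whether Lindenstrauss's theorem on $c_0$ extends to all preduals of $\ell_1$.

Our construction has a parallel in the work of Daws, Haydon, Schlumprecht and White \cite{dhsw} on shift-invariant preduals of $\ell_1(\Z_{})$. They specify a weak$^*$-topology by requiring the point masses to converge, along disjoint infinite sets, to chosen elements of $\ell_1$. The predual then appears as a space of bounded functions obeying the corresponding limit relations, and its geometry can be read from the chosen limits. They observe that a limit may have norm greater than one, in which case the predual is not isometric. We do not require shift invariance, and our limits have the form
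\begin{equation}\label{eq:intro}
\delta_{\gamma_n}\longrightarrow\delta_\xi+\beta g,
\end{equation}
where $g$ has norm at most one and annihilates a finite-dimensional space determined by $\xi$. These relations are consistent for every $\beta<1$. Once $\beta>1/2$, they force bounded sequences in the predual to have centres which behave much like weak$^*$-limits in $\ell_1$, and this obstructs retractions.

Section~\ref{sec:prelim} sets up the framework. In Section~\ref{sec:main} we construct, for each $\lambda>2$, a space $E$ whose dual is within Banach--Mazur distance $\lambda$ of $\ell_1$, and for which no uniformly continuous map $B_{E^{**}}\to E$ fixes the points of $B_E$ (Theorem~\ref{thm:main}). Several known ideas enter the proof. We keep track of the relations by the extension operators of Bourgain and Delbaen \cite{bd}, in the general form of \cite{agm}, and we use the notion of age from \cite{ah}. The use of annihilators in \eqref{eq:intro} was suggested by the dual of the Bourgain--Pisier construction \cite{bp}. Interlacing sequences as an obstruction to uniform continuity are due to Raynaud \cite{ray} and Kalton \cite{kref}. From Kalton \cite{klip,kunif} we also take the device of shrinking the kernel of a quotient map, so that a retraction produces an approximate section.

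In Section~\ref{sec:balls} we turn to positive results, which show that the size of the limits in \eqref{eq:intro} matters. If $d(X^*,\ell_1)<2$, then $B_X$ is a uniform retract of every metric space containing it (Corollary~\ref{cor:two}), so the constant in our construction is sharp. If $X$ is separable and $X^*$ is isometric to an $L_1$ space, then $X$ is a Lipschitz retract of every metric space containing it (Theorem~\ref{thm:iso}). This extends Lindenstrauss's theorem beyond the complemented subspaces of $C(K)$ spaces.

Section~\ref{sec:eg} contains further examples. One is a separable space, not complemented in its bidual, in which every family of closed balls with the finite intersection property has a common point (Theorem~\ref{thm:ip}). This answers a second question going back to Lindenstrauss \cite{mem}; see also \cite{gk,bdu}. Another shows that a retraction from the bidual may fail to exist even when all the iterated duals are separable (Theorem~\ref{thm:james}). Scalars are real throughout.

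\section{Retracts and concrete preduals}\label{sec:prelim}

For a map $r$ between metric spaces, write
\[
\omega_r(t)=\sup\{d(r(p),r(q)):d(p,q)\leq t\}.
\]
A \emph{retraction} of a metric space $M$ onto a subset $A$ is a map $M\to A$ which fixes each point of $A$. We call $A$ a \emph{Lipschitz retract}, or a \emph{uniform retract}, of $M$ if some retraction is Lipschitz, or uniformly continuous. The retract is \emph{absolute} if this holds for every $M$ containing $A$ isometrically. See \cite[Chapter~1]{bl} for background. The closed unit ball of a Banach space $X$ is denoted by $B_X$.

Let $\Gamma$ be a countably infinite set and $X$ a closed subspace of $\ell_\infty(\Gamma)$. The pairing $\ip{x}{a}=\sum_\gamma x(\gamma)a(\gamma)$ induces a map $\iota_X:\ell_1(\Gamma)\to X^*$. As in \cite{dhsw}, we call $X$ a \emph{concrete predual} when $\iota_X$ is an isomorphism onto $X^*$.

Our candidates arise as follows. Suppose that $\Gamma$ is the disjoint union of non-empty finite sets $\Delta_1,\Delta_2,\dots$, and put $\Gamma_n=\Delta_1\cup\dots\cup\Delta_n$ and $\Gamma_0=\emptyset$. Elements of $\Delta_n$ have \emph{rank} $n$. Suppose that to each $\gamma\in\Delta_n$ we have assigned some $a_\gamma\in\ell_1(\Gamma_{n-1})$, and let
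\begin{equation}\label{eq:Xn}
X_n=\{x\in\R^\Gamma:x(\gamma)=\ip{x}{a_\gamma}\text{ for all }\gamma\notin\Gamma_n\}.
\end{equation}
These spaces increase with $n$. By recursion on the rank, each $z\in\R^\Gamma$ agrees on $\Gamma_n$ with exactly one element of $X_n$, which we call $P_nz$. In particular $X_n$ is finite-dimensional.

\begin{lemma}\label{lem:weight}
Let $\nu:\Gamma\to(0,1]$ be bounded away from zero, and put $\|z\|_\nu=\sup_\gamma\nu(\gamma)|z(\gamma)|$. Suppose that $\|P_nz\|_\nu\leq\lambda\|z\|_\nu$ for all $n$ and all $z\in\ell_\infty(\Gamma)$. Let $X$ be the closure of $\bigcup_nX_n$, with the norm $\|\cdot\|_\nu$. Then $\iota_X$ is bounded below. If it is onto, then $d(X^*,\ell_1)\leq\lambda$, and $\iota_X^*$ identifies $X^{**}$ with $\ell_\infty(\Gamma)$ in such a way that the canonical embedding of $X$ is the inclusion and
\begin{equation}\label{eq:bidual}
\|z\|_{X^{**}}\leq\lambda\|z\|_\nu,\qquad z\in\ell_\infty(\Gamma).
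\end{equation}
\end{lemma}
\begin{proof}
Give $\ell_1(\Gamma)$ the norm $\|a\|=\sum_\gamma|a(\gamma)|/\nu(\gamma)$. It is then isometric to $\ell_1$, the dual norm is $\|\cdot\|_\nu$, and $\iota_X$ is contractive. If $a$ is supported on $\Gamma_n$, choose $z$ with $\|z\|_\nu=1$ and $\ip{z}{a}=\|a\|$. Since $\ip{P_nz}{a}=\ip{z}{a}$, we have $\|a\|\leq\lambda\|\iota_Xa\|$. By density this holds for all $a$. The assertions about $X^{**}$ follow on taking adjoints.
\end{proof}

To prove surjectivity, it is enough to know the weak$^*$-limits of the point masses approximately.

\begin{lemma}\label{lem:onto}
Let $X$ be a closed subspace of $\ell_\infty(\Gamma)$, with the supremum norm, such that $\iota_X$ is bounded below. Let $S=\{0\}\cup\{\iota_X\delta_\gamma:\gamma\in\Gamma\}$, and let $K$ be the weak$^*$-closure of $S$. If $K\subseteq S+\beta B_{X^*}$ for some $0<\beta<1$, then $X$ is a concrete predual.
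\end{lemma}
\begin{proof}
Enumerate $S$ as $(f_i)$. The sets $f_i+\beta B_{X^*}$ are weak$^*$-compact, so $K$ can be partitioned into Borel sets $K_i\subseteq f_i+\beta B_{X^*}$. As $X$ embeds isometrically into $C(K)$, each $f\in B_{X^*}$ is represented by a signed measure $\mu$ on $K$ with $\|\mu\|\leq1$. For $x\in B_X$,
\[
\Big|f(x)-\sum_i\mu(K_i)f_i(x)\Big|\leq\sum_i\int_{K_i}|h(x)-f_i(x)|\,d|\mu|(h)\leq\beta.
\]
Thus every element of $B_{X^*}$ is within $\beta$ of the closed subspace $\iota_X(\ell_1(\Gamma))$. By Riesz's lemma this subspace is $X^*$.
\end{proof}

\section{An explicit construction}\label{sec:main}

Fix $\lambda>2$, and put
\begin{equation}
\beta=1-\frac1\lambda\in\Big(\frac12,1\Big),\qquad\kappa=\frac{2\beta-1}{2\beta+1}>0.
\end{equation}
Fix also $D\in\N\cup\{\infty\}$. The main theorem uses only finite $D$; the case $D=\infty$ is needed in Section~\ref{sec:eg}.

We define the sets $\Delta_n$, the vectors $a_\gamma$, and a non-negative integer called the \emph{age} of $\gamma$, by recursion. Each $\Delta_n$ contains a distinguished point $o_n$, of age $0$, with $a_{o_n}=0$. Put $\Delta_1=\{o_1\}$, and suppose that everything has been defined on $\Gamma_n$. For $1\leq p\leq n$, the space of restrictions to $\Gamma_n$ of elements of $X_p$ is already determined, by those equations in \eqref{eq:Xn} with $\gamma\in\Gamma_n\setminus\Gamma_p$. So we may define
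\[
A_{p,n}=\{g\in\ell_1(\Gamma_n):\|g\|_1\leq1,\ \ip{x}{g}=0\text{ for all }x\in X_p\}.
\]
Choose a finite $1/n$-net $G_{p,n}\subseteq A_{p,n}$, which contains $G_{p,n-1}$ if $p<n$. Let $\Delta_{n+1}$ consist of $o_{n+1}$ and all triples $\gamma=(n+1,\xi,g)$, where $\xi$ has rank $p\leq n$ and age less than $D$, and $g\in G_{p,n}$. The age of this triple is one more than the age of $\xi$, and
\begin{equation}
a_\gamma=\delta_\xi+\beta g.
\end{equation}

\begin{lemma}\label{lem:bounded}
For all $n$ and all $z\in\ell_\infty(\Gamma)$, we have $\|P_nz\|_\infty\leq\lambda\|z\|_\infty$.
\end{lemma}
\begin{proof}
Let $\|z\|_\infty\leq1$ and $x=P_nz$. We show that $|x(\gamma)|\leq\lambda$ by induction on the rank $m$ of $\gamma$. This is clear when $m\leq n$ or $\gamma=o_m$. Otherwise $\gamma=(m,\xi,g)$ and $x(\gamma)=x(\xi)+\beta\ip{x}{g}$. Let $p$ be the rank of $\xi$. If $p\geq n$, then $x\in X_p$, so $x(\gamma)=x(\xi)$. If $p<n$, then $x(\xi)=z(\xi)$, so $|x(\gamma)|\leq1+\beta\lambda=\lambda$.
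\end{proof}

Let $X=X^D$ be the closure of $\bigcup_nX_n$ in $\ell_\infty(\Gamma)$, with the supremum norm. If $\xi$ has rank $p$ and age less than $D$, and $g\in\bigcup_mG_{p,m}$, then $(n,\xi,g)\in\Gamma$ for all large $n$, and
\begin{equation}\label{eq:limits}
\lim_{n\to\infty}x(o_n)=0,\qquad\lim_{n\to\infty}x(n,\xi,g)=x(\xi)+\beta\ip{x}{g},\qquad x\in X.
\end{equation}
Indeed, these sequences are eventually constant when $x\in\bigcup_nX_n$. These are the relations \eqref{eq:intro}.

\begin{lemma}\label{lem:predual}
If $D$ is finite, then $X^D$ is a concrete predual of $\ell_1(\Gamma)$.
\end{lemma}
\begin{proof}
By Lemmas~\ref{lem:weight} and~\ref{lem:bounded}, $\iota_X$ is bounded below. We check the remaining hypothesis of Lemma~\ref{lem:onto}. Since $X$ is separable, we need only consider the weak$^*$-limit $f$ of a sequence $(\iota_X\delta_{\gamma_k})$. As $D$ is finite, we may assume that all the $\gamma_k$ have the same age $d$. There is then a chain $\xi_0^k,\dots,\xi_d^k=\gamma_k$ of increasing ranks, in which $\xi_0^k$ is one of the $o_n$ and $\xi_i^k$ has the form $(\,\cdot\,,\xi_{i-1}^k,g_i^k)$ for $i\geq1$. Pass to a subsequence so that, for each $i$, either $\xi_i^k=\xi_i$ is independent of $k$, or its rank tends to infinity. If the first alternative always holds, then $f=\iota_X\delta_{\xi_d}$.

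Otherwise, let $j$ be the first index for which the rank tends to infinity. Take $x\in X_n$, and let $k$ be so large that $\xi_j^k\notin\Gamma_n$. For $i>j$ the vector $g_i^k$ annihilates $X_n$, so $x(\gamma_k)=x(\xi_j^k)$. This value is $0$ if $j=0$, and is $x(\xi_{j-1})+\beta\ip{x}{g_j^k}$ if $j>0$. By density, either $f=0$ or $\|f-\iota_X\delta_{\xi_{j-1}}\|\leq\beta$.
\end{proof}

We next extract geometric information from \eqref{eq:limits}. For an integer $d\geq0$ and $z\in\ell_\infty(\Gamma)$, let $|z|_d$ be the supremum of $|z(\gamma)|$ over those $\gamma$ of age at most $d$. These seminorms increase with $d$, and their supremum is $\|z\|_\infty$.

\begin{lemma}\label{lem:key}
If $\xi$ has rank $p$ and age at most $d$, where $d<D$, then
\[
|x(\xi)|+\beta\dist(x,X_p)\leq|x|_{d+1},\qquad x\in X.
\]
\end{lemma}
\begin{proof}
By \eqref{eq:limits}, $|x(\xi)+\beta\ip{x}{g}|\leq|x|_{d+1}$ for $g\in\bigcup_nG_{p,n}$. By density the same holds on the symmetric set $A=\bigcup_nA_{p,n}$. Hence $|x(\xi)|+\beta t\leq|x|_{d+1}$, where $t=\sup_{g\in A}\ip{x}{g}$. For each $n\geq p$, duality in $\ell_\infty(\Gamma_n)$ gives $u_n\in X_p$ with $|x-u_n|\leq t$ on $\Gamma_n$. The $u_n$ are uniformly bounded on $\Gamma_p$, so they have a cluster point $u\in X_p$. Then $\|x-u\|_\infty\leq t$.
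\end{proof}

The next lemma is where we need $\beta>1/2$.

\begin{lemma}\label{lem:centre}
Let $(x_i)_{i\in I}$ be a bounded family in $X$, and take limits along an ultrafilter on $I$. There is $c\in X$ such that, for all $y\in X$ and all integers $0\leq d<D$,
\begin{equation}\label{eq:centre}
|c-y|_d+\kappa\lim_i\|x_i-c\|_\infty\leq\lim_i|x_i-y|_{d+1}.
\end{equation}
\end{lemma}
\begin{proof}
Put $\rho=\inf_{u\in X}\lim_i\|x_i-u\|_\infty$. If $\rho=0$, then $(x_i)$ is Cauchy along the ultrafilter, and we let $c$ be its limit. So assume that $\rho>0$, and let $z\in\ell_\infty(\Gamma)$ be the pointwise limit of $(x_i)$.

Fix $y\in X$ and $p\in\N$. Nearest points to $x_i-y$ in $X_p$ form a bounded family in a finite-dimensional space, so they converge along the ultrafilter to some $u\in X_p$. Therefore
\[
\lim_i\dist(x_i-y,X_p)=\lim_i\|x_i-y-u\|_\infty\geq\rho.
\]
Apply Lemma~\ref{lem:key} to $x_i-y$, take the limit in $i$, and then take the supremum over $\xi$ of age at most $d$. This gives
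\begin{equation}\label{eq:z}
|z-y|_d+\beta\rho\leq\lim_i|x_i-y|_{d+1},\qquad y\in X.
\end{equation}
Since $\beta+\frac12>1$, we can choose $c\in X$ with $\lim_i\|x_i-c\|_\infty\leq(\beta+\frac12)\rho$. Taking $y=c$ in \eqref{eq:z} shows that $|z-c|_d\leq\rho/2$ for every $d<D$. For general $y$, the triangle inequality and \eqref{eq:z} now give
\[
|c-y|_d+(\beta-\tfrac12)\rho\leq\lim_i|x_i-y|_{d+1}.
\]
Finally, $(\beta-\frac12)\rho=\kappa(\beta+\frac12)\rho\geq\kappa\lim_i\|x_i-c\|_\infty$.
\end{proof}

We call such a point $c$ a \emph{centre} of the family. Taking $y=0$ shows that $\|c\|_\infty\leq(1+\kappa^{-1})\sup_i\|x_i\|_\infty$.

Write $[\N]^N$ for the set of strictly increasing $N$-tuples $\bfn=(n_1,\dots,n_N)$. We say that $\bfm$ and $\bfn$ \emph{interlace} if $m_1<n_1<m_2<\dots<m_N<n_N$. From now on, limits over integer variables are taken along a fixed free ultrafilter on $\N$, and $\lim_\bfn$ means $\lim_{n_1}\cdots\lim_{n_N}$.

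\begin{proposition}\label{prop:conc}
Suppose that $D\geq2N$. Let $F:[\N]^N\to X^D$ be bounded, with $\|F(\bfm)-F(\bfn)\|_\infty\leq\varepsilon$ whenever $\bfm$ and $\bfn$ interlace. Then there is $c\in X^D$ with
\[
\lim_\bfn\|F(\bfn)-c\|_\infty\leq\frac{\varepsilon}{2\kappa}.
\]
\end{proposition}
\begin{proof}
Put $F_N=F$. For $j=N,\dots,1$, let $F_{j-1}(n_1,\dots,n_{j-1})$ be a centre of the family $(F_j(n_1,\dots,n_{j-1},n))_n$. Each $F_j$ is bounded, and $F_0$ is a single point $c\in X^D$. We abbreviate $F_j(n_1,\dots,n_j)$ to $F_j(\bfn)$, and define
\begin{align*}
\sigma_j&=\lim_{n_1}\cdots\lim_{n_j}\|F_j(\bfn)-F_{j-1}(\bfn)\|_\infty,\\
\alpha_j&=\lim_{m_1}\lim_{n_1}\cdots\lim_{m_j}\lim_{n_j}|F_j(\bfm)-F_j(\bfn)|_{2j}.
\end{align*}
Thus $\alpha_0=0$ and $\alpha_N\leq\varepsilon$. Fix the first $j-1$ entries of $\bfm$ and $\bfn$. Two applications of \eqref{eq:centre}, with $d=2j-1$ and $d=2j-2$, give
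\begin{align*}
\lim_{n_j}|F_j(\bfm)-F_j(\bfn)|_{2j}&\geq|F_j(\bfm)-F_{j-1}(\bfn)|_{2j-1}+\kappa\lim_{n_j}\|F_j(\bfn)-F_{j-1}(\bfn)\|_\infty,\\
\lim_{m_j}|F_j(\bfm)-F_{j-1}(\bfn)|_{2j-1}&\geq|F_{j-1}(\bfm)-F_{j-1}(\bfn)|_{2j-2}+\kappa\lim_{m_j}\|F_j(\bfm)-F_{j-1}(\bfm)\|_\infty.
\end{align*}
Combining these and taking the remaining limits, we obtain $\alpha_j\geq\alpha_{j-1}+2\kappa\sigma_j$. Hence $\sum_j\sigma_j\leq\varepsilon/(2\kappa)$, and the triangle inequality finishes the proof.
\end{proof}

We shall apply this to the staircases $s_\bfn\in c_0$ given by
\begin{equation}\label{eq:stair}
s_\bfn(i)=\frac1N\,\#\{j:n_j\geq i\},\qquad\bfn\in[\N]^N.
\end{equation}
The sequence $s_\bfn$ is non-increasing, equals $1$ for $i\leq n_1$, and vanishes for $i>n_N$. If $\bfm$ and $\bfn$ interlace, then $s_\bfn-s_\bfm$ is $1/N$ times the indicator function of $\bigcup_j(m_j,n_j]$.

For $z\in\ell_\infty(\Gamma)$ and $k\in\N$, put
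\[
Qz=(z(o_i))_{i=1}^\infty,\qquad\|z\|_{(k)}=\max\big(\|Qz\|_\infty,\ k^{-1}\|z\|_\infty\big).
\]
This is the weighted supremum norm with weight $1$ at the points $o_i$ and weight $1/k$ elsewhere. Let $Y_{k,N}$ be the space $X^{2N}$ with the norm $\|\cdot\|_{(k)}$, and let
\begin{equation}
E=\Big(\bigoplus_{k,N\in\N}Y_{k,N}\Big)_{c_0}.
\end{equation}

\begin{theorem}\label{thm:main}
The space $E$ satisfies $d(E^*,\ell_1)\leq\lambda$. If $r:B_{E^{**}}\to E$ is any map which fixes each point of $B_E$, then
\begin{equation}\label{eq:main}
\frac1\lambda\leq\omega_r\Big(\frac\lambda k\Big)+\frac{k}{2\kappa}\,\omega_r\Big(\frac1N\Big),\qquad k,N\in\N.
\end{equation}
In particular, $r$ is not uniformly continuous.
\end{theorem}
\begin{proof}
The sequence $QP_nz$ is a truncation of $Qz$, so Lemma~\ref{lem:bounded} gives $\|P_nz\|_{(k)}\leq\lambda\|z\|_{(k)}$. By Lemmas~\ref{lem:weight} and~\ref{lem:predual}, each $Y_{k,N}^*$ is $\lambda$-isomorphic to $\ell_1$. The same is therefore true of their $\ell_1$-sum $E^*$.

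Fix $k$ and $N$. We may assume that the right-hand side of \eqref{eq:main} is finite. Put $Y=Y_{k,N}$. Restricting $r$ to $B_{Y^{**}}$, and composing with the coordinate projection onto $Y$, gives a map $r':B_{Y^{**}}\to Y$ which fixes $B_Y$ and has $\omega_{r'}\leq\omega_r$. Identify $Y^{**}$ with $\ell_\infty(\Gamma)$ as in Lemma~\ref{lem:weight}.

For $\bfn\in[\N]^N$, let $z_\bfn\in\ell_\infty(\Gamma)$ take the value $s_\bfn(i)/\lambda$ at $o_i$ and vanish at all other points. Let $x_\bfn=P_{n_N}z_\bfn$. By \eqref{eq:bidual}, $z_\bfn\in B_{Y^{**}}$. By Lemma~\ref{lem:bounded}, $\|x_\bfn\|_\infty\leq1$, so $x_\bfn\in B_Y$. The function $x_\bfn-z_\bfn$ vanishes at every $o_i$ and agrees with $x_\bfn$ elsewhere. Hence $\|x_\bfn-z_\bfn\|_{(k)}\leq1/k$, and so $\|x_\bfn-z_\bfn\|_{Y^{**}}\leq\lambda/k$.

Put $F(\bfn)=r'(z_\bfn)$. Since $r'$ fixes $x_\bfn$, we have $\|F(\bfn)-x_\bfn\|_{(k)}\leq\omega_r(\l ambda/k)$. It follows that $F$ is bounded, and that
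\begin{equation}\label{eq:large}
F(\bfn)(o_{n_1})\geq\frac1\lambda-\omega_r\Big(\frac\lambda k\Big).
\end{equation}
If $\bfm$ and $\bfn$ interlace, then $\|z_\bfm-z_\bfn\|_{Y^{**}}\leq1/N$ by \eqref{eq:bidual}, and so
\[
\|F(\bfm)-F(\bfn)\|_\infty\leq k\|F(\bfm)-F(\bfn)\|_{(k)}\leq k\,\omega_r(1/N).
\]
Proposition~\ref{prop:conc} gives $c\in X^{2N}$ with $\lim_\bfn\|F(\bfn)-c\|_\infty\leq k\,\omega_r(1/N)/(2\kappa)$. By \eqref{eq:limits}, $\lim_\bfn c(o_{n_1})=0$. Evaluating at $o_{n_1}$ and using \eqref{eq:large}, we obtain \eqref{eq:main}.

If $r$ were uniformly continuous, we could let $N\to\infty$ and then $k\to\infty$ in \eqref{eq:main}, which would give $1/\lambda\leq0$.
\end{proof}

\begin{corollary}
There is a separable Banach space, with dual isomorphic to $\ell_1$, which is neither a Lipschitz retract nor a uniform retract of its bidual. Its unit ball is not a uniform retract of the bidual ball, and so is not an absolute uniform retract.
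\end{corollary}

\section{Preduals and intersections of balls}\label{sec:balls}

The construction needed $\lambda>2$, and we now show that no construction can do better. We say that a Banach space $X$ \emph{has $\theta$-centres}, where $0<\theta<1$, if each finite subset of diameter at most $s$ lies in a closed ball of $X$ of radius $\theta s$. For convex sets with uniform normal structure there is a well-known method of building uniformly continuous retractions by repeatedly shrinking sets; see \cite[Chapter~1]{bl}. Here we have centres only for finite sets, and they need not lie in the convex hull. Separability will reduce matters to finite sets, and a midpoint argument deals with the second difficulty.

Call a map $G$ from a metric space $M$ into $X$ a \emph{$(t,s)$-map}, where $t,s>0$, if it has countable range and $\omega_G(t)\leq s$.

\begin{lemma}\label{lem:smooth}
Suppose that $X$ has $\theta$-centres. For each $(t,s)$-map $G:M\to X$ there is a uniformly continuous $u:M\to X$ with $\sup_M\|u-G\|\leq2s/(1-\theta)$.
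\end{lemma}
\begin{proof}
We first find a $(t/4,\theta s)$-map $G'$ within $2s$ of $G$. Enumerate the range of $G$ without repetitions. For $p\in M$, let $H(p)$ be the first element of this list which is a value of $G$ on the closed ball $B(p,t/4)$. Put $A(p)=H(B(p,t/4))$. If $d(p,q)\leq t/4$, then $H(q)$ occurs in the list no later than $G(p)$, so $A(p)$ is finite. Also $A(p)\subseteq G(B(p,t/2))$, so $A(p)$ has diameter at most $s$.

Only countably many sets occur as $A(p)$. For each such set $A$, choose $c(A)\in X$ within $\theta s$ of all its points, and define
\[
G'(p)=\tfrac12\big(H(p)+c(A(p))\big).
\]
If $d(p,q)\leq t/4$, then $H(p)\in A(q)$ and $H(q)\in A(p)$, so
\[
\|G'(p)-G'(q)\|\leq\tfrac12\|H(p)-c(A(q))\|+\tfrac12\|c(A(p))-H(q)\|\leq\theta s.
\]
Moreover $\|G'(p)-G(p)\|\leq\theta s/2+\|H(p)-G(p)\|\leq2s$.

Iterating, we obtain $(4^{-n}t,\theta^ns)$-maps $G_n$, with $G_0=G$ and $\|G_{n+1}-G_n\|\leq2\theta^ns$ on $M$. They converge uniformly to a map $u$ within $2s/(1-\theta)$ of $G$, and
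\[
\omega_u(4^{-n}t)\leq\theta^ns+\frac{4\theta^ns}{1-\theta}\longrightarrow0.\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:aur}
If a separable Banach space $X$ has $\theta$-centres for some $\theta<1$, then $B_X$ is an absolute uniform retract.
\end{theorem}
\begin{proof}
Let $M$ be a metric space containing $B=B_X$. For $n\geq0$, put $M_n=\{p\in M:\dist(p,B)<2^{-n}\}$. Choose a map $G_n$ from $M_n$ into a countable dense subset of $B$ with $d(p,G_n(p))<2^{-n}$. This is a $(2^{-n},3\cdot2^{-n})$-map. By Lemma~\ref{lem:smooth}, there is a uniformly continuous $u_n:M_n\to X$ within $C2^{-n}$ of $G_n$, where $C=6/(1-\theta)$. Each $u_n$ is bounded, and for $n\geq1$ we have
\begin{equation}\label{eq:cauchy}
\|u_n(p)-u_{n-1}(p)\|\leq3(C+1)2^{-n},\qquad p\in M_n.
\end{equation}

Put $u_{-1}=0$ and $\psi_n(p)=\max\big(0,1-2^{n+1}\dist(p,B)\big)$. The function $\psi_n$ vanishes outside $M_{n+1}$, which is at positive distance from $M\setminus M_n$. So $\psi_n(u_n-u_{n-1})$, extended by zero, is uniformly continuous on $M$. By \eqref{eq:cauchy}, the series
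\[
u=\sum_{n=0}^\infty\psi_n(u_n-u_{n-1})
\]
converges uniformly. For $p\in B$ it telescopes, giving $u(p)=\lim_nu_n(p)=p$. Now compose $u$ with the radial retraction of $X$ onto $B$, which is Lipschitz.
\end{proof}

\begin{corollary}\label{cor:two}
If $d(X^*,\ell_1)<2$, then $B_X$ is an absolute uniform retract.
\end{corollary}
\begin{proof}
The space $X$ is separable, and $X^{**}$ is $\mu$-isomorphic to $\ell_\infty$ for some $\mu<2$. In $\ell_\infty$, a set of diameter $s$ lies in a ball of radius $s/2$. So for each finite $A\subseteq X$ of diameter at most $s$, there is $z\in X^{**}$ within $\mu s/2$ of every point of $A$. Fix $\theta$ with $\mu/2<\theta<1$. The principle of local reflexivity gives an operator $T:\operatorname{span}(A\cup\{z\})\to X$ which fixes $A$ and has norm at most $2\theta/\mu$. Then $Tz$ is within $\theta s$ of every point of $A$, so Theorem~\ref{thm:aur} applies.
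\end{proof}

For isometric preduals we can obtain Lipschitz retractions. We use the following result of Lindenstrauss \cite[Theorem~6.1]{mem}: if $X^*$ is isometric to an $L_1$ space, then every finite family of pairwise intersecting closed balls in $X$ has a common point. The proof passes through Kat\v etov's space of finitely supported distance functions \cite{kat}. The way in which it discards late terms of a dense sequence is akin to Aharoni's embedding into $c_0$ \cite{aha}.

\begin{theorem}\label{thm:iso}
Let $X$ be a separable Banach space whose dual is isometric to an $L_1$ space. Then every metric space $M$ containing $X$ admits a $16$-Lipschitz retraction onto $X$.
\end{theorem}
\begin{proof}
Let $(x_j)$ be dense in $X$. Let $\mathcal K$ consist of those functions on $X$ of the form
\begin{equation}\label{eq:kat}
f(x)=\min_{j\leq n}\big(t_j+\|x-x_j\|\big),\qquad n\in\N,\ t_1,\dots,t_n\in\R,
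\end{equation}
which satisfy $f(x)+f(y)\geq\|x-y\|$ for all $x,y\in X$. Such a function is $1$-Lipschitz, so we may take $t_j=f(x_j)$ in \eqref{eq:kat}. The difference of two members of $\mathcal K$ is bounded, and $\mathcal K$ is separable for the uniform distance. Let $\overline{\mathcal K}$ be its uniform closure.

We first construct a $1$-Lipschitz map $T:\overline{\mathcal K}\to X$ with
\begin{equation}\label{eq:T}
\|T(f)-x\|\leq f(x),\qquad x\in X.
\end{equation}
Let $(f_k)$ be dense in $\mathcal K$, and suppose that $y_l=T(f_l)$ has been chosen, with these properties, for $l<k$. Write $f_k$ as in \eqref{eq:kat}, and consider the closed balls
\[
B(y_l,\|f_k-f_l\|_\infty)\quad(l<k),\qquad B(x_j,f_k(x_j))\quad(j\leq n).
\]
Two balls of the first kind meet by the inductive hypothesis, and two of the second kind meet by the definition of $\mathcal K$. Balls of different kinds meet because $\|y_l-x_j\|\leq f_l(x_j)\leq\|f_k-f_l\|_\infty+f_k(x_j)$. Let $T(f_k)$ be a common point of all the balls. Then \eqref{eq:T} holds for $f_k$ at $x_1,\dots,x_n$, and hence everywhere by \eqref{eq:kat}. This completes the recursion, and $T$ extends by continuity to $\overline{\mathcal K}$.

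For $p\in M$, put $h(p)=\dist(p,X)$ and $h_j(p)=\min_{i<j}d(p,x_i)$, with $h_1=\infty$. Define
\[
\phi_j(p)=d(p,x_j)+5\max\big(0,2h(p)-h_j(p)\big),\qquad F_p(x)=\inf_j\big(\phi_j(p)+\|x-x_j\|\big).
\]
Each $\phi_j$ is $16$-Lipschitz, so $\|F_p-F_q\|_\infty\leq16\,d(p,q)$. Also $F_p(x)\geq d(p,x)$, so $F_p(x)+F_p(y)\geq\|x-y\|$. If $p\in X$, then $F_p(x)=\|x-p\|$, and this function belongs to $\overline{\mathcal K}$.

If $p\notin X$, then $h(p)>0$. Let $i$ be the first index with $d(p,x_i)<2h(p)$. Then $h_i(p)\geq2h(p)$, so $\phi_i(p)=d(p,x_i)$. For all large $j$ we have $h_j(p)\leq6h(p)/5$, and therefore
\[
\phi_j(p)\geq d(p,x_j)+4h(p)\geq d(p,x_j)+2d(p,x_i)\geq\phi_i(p)+\|x_i-x_j\|.
\]
These $j$ can be omitted from the infimum defining $F_p$, so $F_p\in\mathcal K$. Thus $p\mapsto T(F_p)$ is a $16$-Lipschitz map of $M$ into $X$, and it fixes $X$ by \eqref{eq:T}.
\end{proof}

\section{Examples}\label{sec:eg}

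We first record some spaces covered by the last theorem, and then give two variations on the argument of Section~\ref{sec:main}.

\begin{example}
By Theorem~\ref{thm:iso}, the Gurariy space is an absolute Lipschitz retract, and so is the space of continuous affine functions on any metrisable Choquet simplex. The same holds for the isometric predual of $\ell_1$ constructed by Benyamini and Lindenstrauss \cite{bl72}, although it is not isomorphic to a complemented subspace of a $C(K)$ space. So their linear obstruction disappears in the Lipschitz category, while that of Theorem~\ref{thm:main} persists for uniformly continuous maps.
\end{example}

A Banach space has the \emph{finite-infinite intersection property} if a family of closed balls has a common point whenever each finite subfamily does. By weak$^*$-compactness, this holds for every space which is $1$-complemented in its bidual. The converse is the question from \cite{mem,gk,bdu} mentioned in the introduction. Removing the bound on the age gives a counterexample.

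\begin{theorem}\label{thm:ip}
The separable space $X^\infty$ has the finite-infinite intersection property, but is not complemented in its bidual.
\end{theorem}
\begin{proof}
Put $X=X^\infty$, and let $\mathcal B$ be a non-empty family of closed balls in which each finite subfamily has a common point. Let $I$ be the directed set of finite subfamilies containing one fixed ball. For $i\in I$, choose $x_i$ common to the balls in $i$. The family $(x_i)$ is bounded. Let $c$ be a centre for it, with respect to an ultrafilter containing the tails of $I$. Letting $d\to\infty$ in \eqref{eq:centre} gives
\[
\|c-y\|_\infty\leq\lim_i\|x_i-y\|_\infty,\qquad y\in X.
\]
If $B(y,t)\in\mathcal B$, the right-hand side is at most $t$. So $c$ belongs to every ball of $\mathcal B$.

By Lemma~\ref{lem:bounded}, the weak$^*$-limit $Jz=\lim_nP_nz$ defines a bounded operator $J:\ell_\infty(\Gamma)\to X^{**}$. It fixes $\bigcup_nX_n$, and hence fixes $X$. A bounded projection of $X^{**}$ onto $X$ would therefore make $X$ complemented in $\ell_\infty(\Gamma)$. This is impossible, since every infinite-dimensional complemented subspace of $\ell_\infty$ is isomorphic to $\ell_\infty$ \cite{prime}, while $X$ is separable.
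\end{proof}

The bidual of the space in Theorem~\ref{thm:main} is not separable. If we give up the requirement that the dual be isomorphic to $\ell_1$, then this too can be arranged. The concentration estimate needed is of the kind studied in \cite{blpp}.

\begin{theorem}\label{thm:james}
There is a Banach space, all of whose iterated duals are separable, which is not a uniform retract of its bidual.
\end{theorem}
\begin{proof}
Let $W$ be James's space with exponent $3$, consisting of the null sequences with
\[
\|w\|=\sup_{i_0<\dots<i_m}\Big(\sum_{l=1}^m|w(i_l)-w(i_{l-1})|^3\Big)^{1/3}<\infty.
\]
It has codimension one in its bidual, and the unit vectors form a monotone basis. Let $R_n$ be the basis projections, with $R_0=0$. Let $V$ be the space of sequences $v=(v_n)_{n\geq0}$ with $v_n\in R_nW$ and
\[
\|v\|=\sup_{n_0<\dots<n_m}\Big(\sum_{l=1}^m\|v_{n_l}-v_{n_{l-1}}\|^2\Big)^{1/2}<\infty.
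\]
These sequences converge, and $Lv=\lim_nv_n$ defines a contraction $L:V\to W$. By Bellenot's theorem on $J$-sums \cite{bel}, the space $Z=\ker L$ satisfies $Z^{**}\cong V$ and $Z^{**}/Z\cong W$, and $V$ is separable. The iterated duals therefore satisfy $Z^{(n+2)}\cong Z^{(n)}\oplus W^{(n)}$ for $n\geq1$, so all the iterated duals of $V$ are separable.

Let $(v^i)$ be a bounded sequence in $V$, with coordinatewise limit $c$ along our ultrafilter. Then $c\in V$, and
\begin{equation}\label{eq:square}
\|c-y\|^2+\lim_i\|v^i-c\|^2\leq\lim_i\|v^i-y\|^2,\qquad y\in V.
\end{equation}
To see this, note that $\|a+b\|^2\geq\|a\|^2+\|b\|^2$ if $a$ is constant from the index $n$ onwards and $b$ vanishes up to $n$. The variation of $c-y$ beyond $n$ tends to zero, so $c-y$ can be approximated in norm by such an $a$. For this fixed $n$, replacing the coordinates of $v^i-c$ up to $n$ by zero is a change whose norm tends to zero with $i$. This proves \eqref{eq:square}.

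Now repeat the proof of Proposition~\ref{prop:conc} for a bounded map $F:[\N]^N\to V$, using the norm of $V$ in place of each seminorm and \eqref{eq:square} in place of \eqref{eq:centre}. It gives $\alpha_j^2\geq\alpha_{j-1}^2+2\sigma_j^2$. By the Cauchy--Schwarz inequality, if $\|F(\bfm)-F(\bfn)\|\leq\varepsilon$ for interlacing pairs, then there is $c\in V$ with
\begin{equation}\label{eq:sqrt}
\lim_\bfn\|F(\bfn)-c\|\leq\varepsilon\sqrt N.
\end{equation}

Let $V_k$ be $V$ with the norm $\max(\|Lv\|,k^{-1}\|v\|)$. The norm of $V_k^{**}$ is given by the same formula, with $L^{**}$ in place of $L$. Let $U$ be the $\ell_2$-sum of the $V_k$; all its iterated duals are separable. We claim that every retraction $r:U^{**}\to U$ satisfies
\begin{equation}\label{eq:james}
1\leq\omega_r(2/k)+k\sqrt N\,\omega_r(2N^{-2/3}),\qquad k,N\in\N.
\end{equation}
Assume that the right-hand side is finite, and let $r':V_k^{**}\to V_k$ be the induced retraction. For $w\in W$ and $n\geq1$, let $S_nw\in V$ vanish before the index $n$ and equal $R_nw$ from there on. The weak$^*$-limit $Sw=\lim_nS_nw$ defines a contraction $S:W\to V^{**}$ with $L^{**}Sw=w$.

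In $W$, the staircases \eqref{eq:stair} have norm one, and $\|s_\bfm-s_\bfn\|\leq(2N)^{1/3}/N\leq2N^{-2/3}$ for interlacing pairs. Put $F(\bfn)=r'(Ss_\bfn)$. In $V_k^{**}$, the point $Ss_\bfn$ is within $2/k$ of $S_{n_N}s_\bfn\in V_k$. So $F$ is bounded and $\|LF(\bfn)-s_\bfn\|\leq\omega_r(2/k)$. Apply \eqref{eq:sqrt} with $\varepsilon=k\,\omega_r(2N^{-2/3})$, and evaluate $LF(\bfn)-Lc$ at $n_1$. Since $s_\bfn(n_1)=1$ and $Lc$ is a null sequence, \eqref{eq:james} follows.

Suppose finally that $r$ is uniformly continuous. Subdividing line segments shows that $\omega_r(s)\leq C(s+1)$ for some $C$ and all $s>0$. For $t>0$, the map $z\mapsto r(tz)/t$ is then a retraction with modulus at most $C(s+1/t)$. Applying \eqref{eq:james} to it, and letting $t\to\infty$, gives
\[
1\leq2C/k+2CkN^{-1/6}.
\]
This is false for $k>4C$ and $N$ large.
\end{proof}

\section{Questions}

The results above leave the following cases undecided.

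\begin{enumerate}
\item If $d(X^*,\ell_1)=2$, must $B_X$ be an absolute uniform retract?
\item Is there $\lambda>1$ such that every $X$ with $d(X^*,\ell_1)<\lambda$ is an absolute Lipschitz retract?
\item Can the constant $16$ in Theorem~\ref{thm:iso} be replaced by $2$, as it can for $C(K)$ spaces \cite{kext}?
\item Is every subspace of $c_0$ a Lipschitz retract of its bidual?
\item Is every shift-invariant predual of $\ell_1(\mathbb Z)$ a Lipschitz retract of its bidual?
\end{enumerate}

\begin{thebibliography}{99}

\bibitem{aha} I. Aharoni, ``Every separable metric space is Lipschitz equivalent to a subset of $c_0^+$'', \emph{Israel J. Math.} 19 (1974) 284--291.

\bibitem{agm} S.\,A. Argyros, I. Gasparis, P. Motakis, ``On the structure of separable $\mathcal L_\infty$-spaces'', \emph{Mathematika} 62 (2016) 685--700.

\bibitem{ah} S.\,A. Argyros, R.\,G. Haydon, ``A hereditarily indecomposable $\mathcal L_\infty$-space that solves the scalar-plus-compact problem'', \emph{Acta Math.} 206 (2011) 1--54.

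\bibitem{bdu} P. Bandyopadhyay, S. Dutta, ``Almost constrained subspaces of Banach spaces'', \emph{Proc. Amer. Math. Soc.} 132 (2004) 107--115.

\bibitem{bel} S.\,F. Bellenot, ``The $J$-sum of Banach spaces'', \emph{J. Funct. Anal.} 48 (1982) 95--106.

\bibitem{bl72} Y. Benyamini, J. Lindenstrauss, ``A predual of $l_1$ which is not isomorphic to a $C(K)$ space'', \emph{Israel J. Math.} 13 (1972) 246--254.

\bibitem{bl} Y. Benyamini, J. Lindenstrauss, ``Geometric nonlinear functional analysis, Vol.~1'' (American Mathematical Society, Providence, 2000).

\bibitem{bd} J. Bourgain, F. Delbaen, ``A class of special $\mathcal L_\infty$ spaces'', \emph{Acta Math.} 145 (1980) 155--176.

\bibitem{bp} J. Bourgain, G. Pisier, ``A construction of $\mathcal L_\infty$-spaces and related Banach spaces'', \emph{Bol. Soc. Brasil. Mat.} 14 (1983) 109--123.

\bibitem{blpp} B.\,M. Braga, G. Lancien, C. Petitjean, A. Proch\'azka, ``On Kalton's interlaced graphs and nonlinear embeddings into dual Banach spaces'', \emph{J. Topol. Anal.} 15 (2023) 467--494.

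\bibitem{dhsw} M. Daws, R. Haydon, Th. Schlumprecht, S. White, ``Shift invariant preduals of $\ell_1(\mathbb Z)$'', \emph{Israel J. Math.} 192 (2012) 541--585. arXiv:1101.5696.

\bibitem{gk} G. Godefroy, N.\,J. Kalton, ``The ball topology and its applications'', \emph{Contemp. Math.} 85 (1989) 195--237.

\bibitem{glz} G. Godefroy, G. Lancien, V. Zizler, ``The non-linear geometry of Banach spaces after Nigel Kalton'', \emph{Rocky Mountain J. Math.} 44 (2014) 1529--1583.

\bibitem{kref} N.\,J. Kalton, ``Coarse and uniform embeddings into reflexive spaces'', \emph{Q. J. Math.} 58 (2007) 393--414.

\bibitem{kext} N.\,J. Kalton, ``Extending Lipschitz maps into $C(K)$-spaces'', \emph{Israel J. Math.} 162 (2007) 275--315.

\bibitem{klip} N.\,J. Kalton, ``Lipschitz and uniform embeddings into $\ell_\infty$'', \emph{Fund. Math.} 212 (2011) 53--69.

\bibitem{kunif} N.\,J. Kalton, ``The uniform structure of Banach spaces'', \emph{Math. Ann.} 354 (2012) 1247--1288.

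\bibitem{kat} M. Kat\v etov, ``On universal metric spaces'', in ``General topology and its relations to modern analysis and algebra, VI'', pp.~323--330 (Heldermann, Berlin, 1988).

\bibitem{mem} J. Lindenstrauss, ``Extension of compact operators'', \emph{Mem. Amer. Math. Soc.} 48 (1964).

\bibitem{lin} J. Lindenstrauss, ``On nonlinear projections in Banach spaces'', \emph{Michigan Math. J.} 11 (1964) 263--287.

\bibitem{prime} J. Lindenstrauss, ``On complemented subspaces of $m$'', \emph{Israel J. Math.} 5 (1967) 153--156.

\bibitem{ray} Y. Raynaud, ``Espaces de Banach superstables, distances stables et hom\'eomorphismes uniformes'', \emph{Israel J. Math.} 44 (1983) 33--52.

\bibitem{sofi} M.\,A. Sofi, ``Implications of an affirmative solution to the Lindenstrauss problem'', preprint (2026). arXiv:2605.06003.

\end{thebibliography}
\end{document}
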